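\documentclass[reqno]{amsart}
\usepackage{amssymb, hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}
\title[Critical scattering for the INLS equation]{On global well-posedness and scattering for the inhomogeneous nonlinear Schr\"odinger equation at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem for the defocusing cubic inhomogeneous nonlinear Schr\"odinger equation
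$$
iu_t+\Delta u-|x|^{-b}|u|^2u=0,\qquad x\in\R^3,\quad 0\le b<1.
$$
We prove that every radial datum in the scale-invariant space $\dot H^{(1+b)/2}(\R^3)$ gives a global solution which scatters. We assume neither smallness, nor finite mass, nor an a priori bound on the solution. For $b=0$ this is the radial case of the scattering conjecture for the cubic equation in $\dot H^{1/2}(\R^3)$. The proof applies an almost conservation law, valid on exponentially long time intervals, to the pseudoconformal transform of the solution.
\end{abstract}

\maketitle

\section{Introduction}

We consider the initial value problem (IVP) for the defocusing cubic inhomogeneous nonlinear Schr\"odinger equation (INLS)
\begin{equation}\label{INLS}
\left\{\begin{array}{cl}
i\partial_tu+\Delta u-|x|^{-b}|u|^2u=0, & \quad t\in\R,\ x\in\R^3,\\
u(0,x)=u_0(x),&
\end{array}\right.
\end{equation}
where $0\le b<1$. When $b=0$ this is the classical cubic equation (NLS). A variable coefficient in front of the nonlinearity appears in models of laser beams guided by a plasma channel; see \cite{GUZMAN} and its references.

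The equation is invariant under $u\mapsto\lambda^{\frac{2-b}{2}}u(\lambda^2t,\lambda x)$, and this scaling preserves the $\dot H^s$ norm of the data exactly when
$$
s=s_c=\frac{1+b}{2}.
$$
Sufficiently regular solutions conserve the mass and the energy
$$
M[u]=\int|u|^2dx,\qquad E[u]=\frac12\int|\nabla u|^2dx+\frac14\int|x|^{-b}|u|^4dx.
$$
Since $0<s_c<1$, both may be infinite for data in $\dot H^{s_c}$, and no known conserved quantity controls the critical norm.

Let us recall what is known for the INLS equation with a general power. Genoud-Stuart \cite{GENSTU} developed the $H^1$ theory. Guzm\'an \cite{GUZMAN} used Strichartz estimates to treat local well-posedness in $H^s$ for $s>s_c$ and global existence for small data. He left the critical regularity open, and named scattering as a goal of the theory. The critical local theory was later obtained by Aloui-Tayachi \cite{AT} and Campos-Correia-Farah \cite{CCF}. For large data in the defocusing case, scattering is known at the level of the energy: see Dinh \cite{DINH} for intercritical powers, and Park \cite{PARK} and Yang-Zhang-Liu \cite{YZL} for the energy-critical one. When $s_c=\frac12$, Wang-Xu \cite{WX} proved scattering for solutions that are assumed to stay bounded in the critical space.

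The case $b=0$ has a longer history. Scattering in $H^1$ is due to Ginibre-Velo \cite{GV}. Bourgain \cite{BOURGAIN} and Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} went below the energy space. The strongest results we know are the following.

\begin{theorem}\label{NLS}
Let $b=0$.
\begin{enumerate}
\item \textup{(Dodson \cite{DODSON} for radial data, Su-Zhao \cite{SZ} in general.)} If $u_0\in H^s$ with $s>\frac12$, the solution is global and scatters.
\item \textup{(Kenig-Merle \cite{KM}.)} A solution that stays bounded in $\dot H^{1/2}$ on its maximal interval of existence is global and scatters.
\end{enumerate}
\end{theorem}

It is conjectured that every datum in $\dot H^{1/2}$ gives a global scattering solution; see the introduction of \cite{SZ}. Dodson \cite{DODSON2} obtained this under additional integrability and regularity assumptions on the data, and in \cite{DODSONW} he proved the analogous conjecture for the radial cubic wave equation.

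Our goal is to prove the conjecture for radial data, in the whole range $0\le b<1$.

\begin{theorem}\label{MAIN}
Let $0\le b<1$ and $s=\frac{1+b}2$. For every radial $u_0\in\dot H^s(\R^3)$, the IVP \eqref{INLS} has a unique global solution
$$
u\in C\big(\R;\dot H^s(\R^3)\big)\cap L^{\frac8{1-b}}\big(\R;L^4(\R^3,|x|^{-b}dx)\big).
$$
On bounded time intervals it depends continuously on $u_0$. Moreover, $u$ is bounded in $\dot H^s$, and there exist $u_\pm\in\dot H^s$ such that
$$
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^s}=0.
$$
If in addition $u_0\in L^2$, the convergence holds in $H^s$.
\end{theorem}

\begin{corollary}
The defocusing cubic NLS equation in $\R^3$ is globally well-posed and scatters for all radial data in $\dot H^{1/2}(\R^3)$.
\end{corollary}

\begin{remark}
We do not treat non-radial data or other powers. The proof uses radial symmetry, and it uses that the nonlinearity is a polynomial in $u$ and $\bar u$. The space-time bound we obtain is uniform on compact sets of data. We do not prove that it depends only on $\|u_0\|_{\dot H^s}$.
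\end{remark}

Critical data cause two difficulties. At high frequencies there is no power of the frequency to gain from scaling. At low frequencies the mass is infinite, so it cannot be used to bound the Morawetz quantity. The proof has three steps.

First, we run the $I$-method of \cite{CKSTT} with cutoffs in the \emph{time} frequency, which commute with $|x|^{-b}$. A solution with small truncated energy is split into a radiation term, bounded globally in time, and a remainder whose component at time frequency $\omega$ has flux of order $\exp(-|\omega|^{2/3})$. It follows that the energy truncated at time frequency $\Lambda$ stays under control for a time $\exp(c\Lambda^{2/3})$.

Second, this exponential makes a logarithmic gain from the data sufficient. Such a gain holds at some scales, because the dyadic pieces of a function in $\dot H^s$ are square summable.

Third, we apply the estimate to the pseudoconformal transform of $u$, on a geometric sequence of time intervals. Passing from one interval to the next contracts the nonlinear part of the solution. Square summability in phase space allows one frequency threshold to serve for all the intervals. This gives global existence and scattering together, without a Morawetz inequality.

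Several ingredients have precedents. The combination of radial Sobolev inequalities, local smoothing and the $I$-method is due to Dodson \cite{DODSON}. He also applied conformal energies to the nonlinear part of a solution with critical data in \cite{DODSON2,DODSONW}. Replacing space derivatives by time derivatives goes back to Kato \cite{KATO} and Pecher \cite{PECHER}, and the derivative-free scattering norm follows Cazenave-Weissler \cite{CW}. The exponentially slow exchange of energy between slow and fast modes is familiar from Hamiltonian perturbation theory \cite{BGG}.

Section 2 contains the notation and the linear estimates, and Section 3 the local theory. In Section 4 we prove the long time estimate and then Theorem \ref{MAIN}.

\section{Notation and preliminaries}

From now on
$$
s=\frac{1+b}{2},\qquad q=\frac{8}{1-b},\qquad p=\frac{8}{3+b},\qquad F(u)=|x|^{-b}|u|^2u,
$$
so that $\frac1p+\frac1q=\frac12$ and $\frac1p-\frac1q=\frac s2$. Constants implied by $\lesssim$ depend only on $b$. We write $L^4_b=L^4(|x|^{-b}dx)$ and $\la f,g\ra=\int f\bar g\,dx$. In mixed norms the time exponent comes first. Radial functions are viewed as functions of $r=|x|$. The letters $\nu,Y,\Lambda,\lambda,\mu$ denote dyadic numbers. We set
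$$
\G f(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}f(t')\,dt',\qquad D_\tau f(t)=f(t+\tau)-f(t).
$$

Let $w(x)=|x|^{-s}$ for $|x|\le1$ and $w(x)=|x|^{-2/3}$ for $|x|\geq1$. We use the spaces
\begin{align*}
&X_0=L^\infty L^2\cap L^2L^6, && X=X_0\cap\la x\ra^{2/3}L^2L^2,\\
&N_0=L^1L^2+L^2L^{6/5}, && N=N_0+\la x\ra^{-2/3}L^2L^2,\\
&S(I)=L^q(I;L^4_b),\quad S=S(\R), && W=S+W_0,
\end{align*}
where $\|f\|_{W_0}=\||x|^{-b/2}w^{-1}f\|_{L^\infty_{t,x}}$.

Fix an even smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. The projections in space and in time are
$$
P_{\le Y}=\chi(|\nabla|/Y),\qquad Q_{\le\nu}=\chi(i\partial_t/\nu).
$$
We put $Q_{>\nu}=1-Q_{\le\nu}$ and $Q_\nu=Q_{\le\nu}-Q_{\le\nu/2}=q_\nu(i\partial_t)$, and similarly for $P$. The \emph{time frequency} $\omega$ is the variable that corresponds to $i\partial_t$. Thus $Q_\nu e^{it\Delta}=e^{it\Delta}q_\nu(-\Delta)$. For a space-time norm $B$ we let
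$$
[f]_B=\Big(\sum_\nu\nu^s\|Q_\nu f\|_B^2\Big)^{1/2}.
$$

\begin{lemma}\textbf{(Sobolev inequalities)}\label{SOB}
We have
$$
\|g\|_{L^4_b}\lesssim\|g\|_2^{\frac{1-b}4}\|g\|_6^{\frac{3+b}4},\qquad \|g\|_{L^4_b}^4\lesssim\|g\|_{\dot H^s}^2\|\nabla g\|_2^2 .
$$
In particular $X_0\subset L^pL^4_b$. If $g$ is radial, then
\begin{gather*}
|g|\lesssim r^{-1/2}\|\nabla g\|_2,\qquad |g|^2\lesssim r^{-2}\|g\|_2\|\nabla g\|_2,\\
|g|^3\lesssim r^{-2+b/2}\|g\|_{L^4_b}^2\|\nabla g\|_2,\qquad |g|^4\lesssim r^{-2}\|g\|_6^3\|\nabla g\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
For the first bound, split the integral at $|x|=\|g\|_2/\|g\|_6$ and use H\"older's inequality. The second follows from the Hardy-Sobolev embedding $\dot H^{(1+s)/2}\subset L^4_b$. The radial bounds follow from $|g(r)|^n\le n\int_r^\infty|g|^{n-1}|g'|$ and Cauchy-Schwarz.
\end{proof}

\noindent\textbf{Strichartz type estimates.} The Strichartz estimates \cite{KT} read
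\begin{equation}\label{STR}
\|e^{it\Delta}g\|_{X_0}\lesssim\|g\|_2,\qquad\|\G f\|_{X_0}\lesssim\|f\|_{N_0}.
\end{equation}
We also use the following smoothing estimate, which is \cite[Theorem 1.3]{MIZ} with zero potential (see also \cite{IK}). If $u=e^{it\Delta}g+\G(f_1+f_2)$, then
\begin{multline}\label{SMO}
\|u\|_{L^2L^6}+\|\la x\ra^{-2/3}|\nabla|^{1/2}u\|_{L^2L^2}\\
\lesssim\|g\|_2+\|f_1\|_{L^2L^{6/5}}+\|\la x\ra^{2/3}|\nabla|^{-1/2}f_2\|_{L^2L^2}.
\end{multline}
Pitt's inequality $\||\xi|^{-b/4}\hat g\|_4\lesssim\||x|^{b/4}g\|_{4/3}$ (see \cite{BECKNER}) and the explicit formula for the propagator give $\|e^{it\Delta}g\|_{L^4_b}\lesssim|t|^{-\frac{3+b}4}\||x|^{b/4}g\|_{4/3}$. Hence, by the Hardy-Littlewood-Sobolev inequality,
\begin{equation}\label{KATO}
\big\|\G(|x|^{-b}f_1f_2f_3)\big\|_S\lesssim\|f_1\|_S\|f_2\|_S\|f_3\|_S .
\end{equation}

\begin{lemma}\label{LIN}
Let $\nu\ge8$ and $\|u\|_{X_\nu}=\|u\|_X+\nu^{-1/2}\|\nabla u\|_{L^\infty L^2}$. Then
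$$
\|Q_\nu e^{it\Delta}g\|_{X_\nu}\lesssim\|q_\nu(-\Delta)g\|_2,\qquad\|Q_\nu\G f\|_{X_\nu}\lesssim\|Q_\nu f\|_N .
$$
\end{lemma}

\begin{proof}
The operator $P_{>1/2}|\nabla|^{-1/2}$ has an integrable, rapidly decaying kernel, so it is bounded on $\la x\ra^{\pm2/3}L^2$. The $X$ bounds for the $P_{>1/2}$ parts then follow from \eqref{STR} and \eqref{SMO}, together with duality for the $L^\infty L^2$ norm and Minkowski's inequality for sources in $L^1L^2$. This proves the first estimate.

Let $u=Q_\nu\G f$. On the Fourier support of $P_{\le1/2}u$ we have $|\omega-|\xi|^2|\gtrsim\nu$. By Plancherel's theorem and Bernstein's inequality, $\|P_{\le1/2}u\|_{L^2L^2}\lesssim\nu^{-1/2}\|Q_\nu f\|_N$, and Bernstein's inequality gives the $X$ bound.

Finally, $Q_\nu f=f'+f''$ with $\nu^{-1}\|f'\|_{L^\infty L^2}+\nu^{-1/2}\|f''\|_{L^\infty L^{6/5}}\lesssim\|Q_\nu f\|_N$. Pairing $\Delta u=Q_\nu f-i\partial_tu$ with $u$ gives the gradient bound.
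\end{proof}

\begin{lemma}\label{TRI}
We have
\begin{align}
\||x|^{-b}f_1f_2g\|_{N_0}&\lesssim\big\|\,\|f_1\|_{L^4_b}\|f_2\|_{L^4_b}\|g\|_{L^4_b}\big\|_{L^{p'}_t}\le\|f_1\|_S\|f_2\|_S\|g\|_{L^pL^4_b},\label{TRI0}\\
\||x|^{-b}f_1f_2g\|_{N}&\lesssim\|f_1\|_W\big(\|f_2\|_W\|g\|_{L^pL^4_b}+\|f_2\|_W\|wg\|_{L^2L^2}\big).\label{TRI1}
\end{align}
Both norms of $g$ in \eqref{TRI1} are $\lesssim\|g\|_X$. If $\|f_2\|_W$ is replaced by $\|f_2\|_{W_0}$, the first summand in \eqref{TRI1} can be dropped.
\end{lemma}

\begin{proof}
The first estimate follows from H\"older's inequality and duality, since $X_0\subset L^pL^4_b$. For the second, $\||x|^{-b/2}fg\|_{L^2L^2}$ is at most $\|f\|_S\|g\|_{L^pL^4_b}$ and at most $\|f\|_{W_0}\|wg\|_{L^2L^2}$. As $w1_{|x|\le1}\in L^3$, multiplication by $|x|^{-b/2}f$ maps $X$ to $L^2L^2$ with norm $\lesssim\|f\|_W$. By duality it maps $L^2L^2$ to $N$.
\end{proof}

We close this section with two remarks on time frequencies.

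\begin{remark}
For each of the norms $B$ above,
\begin{equation}\label{DIFF}
\|Q_\nu f\|_B\lesssim\int\frac{\nu\,\|D_\tau f\|_B}{\la\nu\tau\ra^{10}}\,d\tau,\qquad
\|D_\tau Q_\nu f\|_B\lesssim\min(1,\nu|\tau|)\|Q_\nu f\|_B .
\end{equation}
Bernstein's inequality in $t$ gives $\|Q_\nu f\|_{L^\infty L^4_b}\lesssim\nu^{1/p}\|Q_\nu f\|_{L^pL^4_b}$. By real interpolation, if $f=\sum_\nu Q_\nu f$, then
\begin{equation}\label{EMB}
\|f\|_S\lesssim[f]_{X_0}.
\end{equation}
Also, by \eqref{STR},
\begin{equation}\label{BES}
[e^{it\Delta}g]_{X_0}\lesssim\|g\|_{\dot H^s},\qquad[\G f]_{X_0}+\Big\|\int e^{-it\Delta}f(t)\,dt\Big\|_{\dot H^s}\lesssim[f]_{N_0}.
\end{equation}
\end{remark}

\begin{remark}
Let $I$ be a bounded interval, $c:I\to[0,1]$ monotone, $\gamma=1_Ic$ and $d(t)=1+\operatorname{dist}(t,I)$. Since $\gamma$ has total variation at most $2$,
\begin{equation}\label{BV}
\|d^3D_\tau\gamma\|_{L^n}\lesssim\la\tau\ra^3|\tau|^{1/n}\qquad(1\le n\le3).
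\end{equation}
Together with Bernstein's inequality in $t$ and $p\ge2$, this gives
\begin{equation}\label{CUT}
\|(D_\tau\gamma)Q_\nu f\|_{B}\lesssim\min(1,\nu|\tau|)^{1/p}\|Q_\nu f\|_{B}
\end{equation}
for $B=L^pL^4_b$ and for $B=w^{-1}L^2L^2$.
\end{remark}

\section{Local well-posedness}

The critical local theory for \eqref{INLS} is known \cite{CW0,AT,CCF}. We need a version in which the smallness condition involves only the norm $S$, and which allows a coefficient:
\begin{equation}\label{COEF}
i\partial_tu+\Delta u=c(t)F(u),\qquad u(t_0)=u_0 .
\end{equation}
Here $c$ is continuous and monotone, with values in $[0,1]$. A \emph{solution} on $I=[t_0,t_1]$ is a function in $S(I)$ that satisfies Duhamel's formula. By \eqref{KATO}, solutions are unique.

\begin{lemma}\label{LOCN}
If $J$ is a bounded interval and $u_1,u_2,u_3\in S$, then
$$
\big[1_Jc\,|x|^{-b}u_1\bar u_2u_3\big]_{N_0}\lesssim\sum_{i=1}^3[u_i]_{X_0}\prod_{l\ne i}\|u_l\|_{S(J)} .
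$$
\end{lemma}

\begin{proof}
Call the function $f$ and let $\gamma=1_Jc$. If $t$ and $t+\tau$ both lie in $J$, we expand $D_\tau f(t)$ by the product rule. If only one of them does, then $|D_\tau f|$ is $|D_\tau\gamma|$ times the trilinear expression at that time. By \eqref{TRI0}, \eqref{DIFF} and \eqref{CUT},
$$
\|Q_\nu f\|_{N_0}\lesssim\sum_i\Big(\prod_{l\neq i}\|u_l\|_{S(J)}\Big)\sum_{\nu'}\min(1,\nu'/\nu)^{1/p}\|Q_{\nu'}u_i\|_{X_0}.
$$
Since $0<\frac s2<\frac1p$, Schur's test concludes the proof.
\end{proof}

\begin{proposition}\label{LWP}
There is $\eta_1>0$ such that the following hold for $u_0\in\dot H^s$.
\begin{itemize}
\item[(i)] If $\|e^{i(t-t_0)\Delta}u_0\|_{S(I)}\le\eta_1$, then \eqref{COEF} has a solution with $\|u\|_{S(I)}\le2\eta_1$.
\item[(ii)] A solution on $I$ belongs to $C(I;\dot H^s)$, and to $C(I;H^s)$ if $u_0\in H^s$. It depends continuously on $u_0$ in $S(I)\cap C(I;\dot H^s)$. The function $G=cF(u)$ satisfies
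\begin{equation}\label{REG}
\lim_{\tau\to0}\ \sup_{J\subset I,\ |J|\le\tau}\big(\|1_JG\|_{N_0}+[1_JG]_{N_0}\big)=0 .
\end{equation}
\item[(iii)] Let $c=1$. If the maximal solution satisfies $\|u\|_{S([t_0,T^*))}<\infty$, then $T^*=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^s$ as $t\to\infty$. If $u_0\in H^s$, it converges in $H^s$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{KATO} by the contraction principle. Note that $e^{it\Delta}u_0\in S$, by \eqref{EMB} and \eqref{BES}.

In the situation of (i), define the iterates on all of $\R$ by $u_{n+1}=e^{i(t-t_0)\Delta}u_0+\G(1_IcF(u_n))$. Lemma \ref{LOCN} and \eqref{BES} give $[u_{n+1}]_{X_0}\le C\|u_0\|_{\dot H^s}+C\eta_1^2[u_n]_{X_0}$. Hence $[u]_{X_0}\lesssim\|u_0\|_{\dot H^s}$, and for $J\subset I$
$$
\Big\|\int_Je^{-it\Delta}G\,dt\Big\|_{\dot H^s}\lesssim[1_JG]_{N_0}\lesssim\|u\|_{S(J)}^2\|u_0\|_{\dot H^s}.
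$$
Since $I$ is bounded, $G\in N_0$ by \eqref{TRI0}. If $u_0\in L^2$, the same estimate gives $\|u\|_{X_0}\lesssim\|u_0\|_2$ and $\|1_JG\|_{N_0}\lesssim\|u\|_{S(J)}^2\|u_0\|_2$. Differences of solutions are estimated by \eqref{KATO} and Lemma \ref{LOCN}. Parts (ii) and (iii) follow by dividing the time interval into finitely many pieces on which the $S$ norm of $u$ is small.
\end{proof}

We call $U\in C(I;H^s)$ \emph{regular} if it is given by Duhamel's formula with a source $G=(i\partial_t+\Delta)U$ that satisfies \eqref{REG}.

\section{Global well-posedness}

\subsection{Long time estimates}

Let $\eta\in(0,1)$ be a constant to be fixed below. For large $\Lambda$ we set
$$
\delta_0=\Lambda^{-1/16},\qquad T_*=\exp(\Lambda^{2/3}/20),\qquad
m(\nu)=\min\big\{\nu^{1/2},\ \Lambda^{3/8}\nu^{1/8}+\eta^{-1}\delta_0\nu^{s/2}\big\}.
$$
We always assume $\delta_0\le\eta$. Then $m(\nu)=\nu^{1/2}$ for $\nu\le\Lambda$, the function $\nu^{-1/8}m(\nu)$ is nondecreasing, and
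\begin{equation}\label{WEIGHT}
m(\nu)\ge\eta^{-1}\delta_0\nu^{s/2}\quad(\nu\ge1),\qquad m(\nu)\lesssim(\nu/\nu')^{s/2}m(\nu')\quad(\nu\ge\nu'\ge\Lambda).
\end{equation}
The truncated energy with coefficient $c$ is
$$
\E_c(g)=\|g\|_m^2+c\|P_{\le1}g\|_{L^4_b}^4,\qquad\|g\|_m=\|m(-\Delta)g\|_2 .
$$

\begin{proposition}\label{KEY}
There are $K\ge1$ and $\eta>0$, depending only on $b$, such that the following holds for every $c_0\in(0,1]$ and all $\Lambda\ge\Lambda_0(b,c_0)$. Let $0<\delta\le\delta_0$ and $T_1\le T_*$. Let $c:[0,T_1]\to[c_0,1]$ be $C^1$ and nonincreasing, and let $U$ be a radial regular function on $[0,T_1]$ with
$$
i\partial_tU+\Delta U=cF(U)+f,\qquad\E_1(U(0))\le\delta^2 .
$$
Assume that $\|f\|_{L^2L^2}\le\Lambda^{-8}\delta$ and that, for some $k\geq0$ with $\|k\|_{L^1}\le\Lambda^{-8}$,
\begin{equation}\label{FORCE}
\|f(t)-f(t')\|_2\le\big(k(t)+k(t')\big)\big(\|U(t)-U(t')\|_2+\delta|t-t'|^{1/2}\big).
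\end{equation}
Then $\E_{c(t)}(U(t))\le K^2\delta^2$ on $[0,T_1]$. Moreover $U=U_1+U_2$ with radial summands such that
\begin{equation}\label{SPLIT}
\|\nabla U_1\|_{L^\infty L^2}+\|U_2\|_{L^\infty L^2}+\|U_2\|_S+\||x|^{1/2}U_2\|_{L^{8/3}L^\infty}\le\Lambda^2 .
\end{equation}
\end{proposition}

It will be important that $K$ does not depend on $c_0$. In this subsection, $A\lessapprox B$ means $A\le C(\log\Lambda)^CB$, where $C$ may depend on $b,c_0,K,\eta$. The symbol $o(1)$ refers to $\Lambda\to\infty$. Since $\delta\le\Lambda^{-1/16}$, any quantity $\lessapprox\delta^{1/2}$ is $o(1)$.

We now set up a continuity argument. Choose $\pi\in C_c^\infty((-1,1))$ with $\sum_{j\in\mathbb Z}\pi(\omega-j)=1$, and let
$$
\Pi_j=\pi(i\partial_t-j),\qquad\Pi^{\lo}=\sum_{|j|\le8}\Pi_j,\qquad\Pi^{\hi}=1-\Pi^{\lo},\qquad\sigma_j=\exp(-|j|^{2/3}).
$$
The slow part of the solution will be measured, for radial $g$ and time intervals $J$, by
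$$
\|g\|_\sigma=\sup_{r>0}\ \sup_{|J|\ge\la r\ra}\frac{(r\la r\ra)^{1/2}\,\|g(\cdot,r)\|_{L^2(J)}}{\sigma^{2/3}+\sigma|J|^{1/2}} .
$$
The radiation, which has time frequencies in $|\omega|\ge8$, will be measured by
$$
\|z\|_Z=\Big(\sum_{\nu\ge8}m(\nu)^2\zeta_\nu^2\Big)^{1/2},\qquad\zeta_\nu=\|Q_\nu z\|_{X_\nu}.
$$
By \eqref{EMB}, \eqref{WEIGHT} and the last inequality in Lemma \ref{SOB}, radial $z$ satisfy
\begin{equation}\label{ZEMB}
\|z\|_S\lesssim\eta\delta_0^{-1}\|z\|_Z,\qquad\||x|^{1/2}z\|_{L^{8/3}L^\infty}\lesssim\sum_\nu\nu^{1/8}\zeta_\nu\lesssim\delta_0^{-1}\|z\|_Z .
\end{equation}

Given $T\le T_1$, put $I=[0,T]$, $\gamma=1_Ic$, $d(t)=1+\operatorname{dist}(t,I)$ and $G=\gamma F(U)+1_If$. We redefine $U$ outside $I$ by $U=e^{it\Delta}U(0)+\G G$, so that it is a free solution there. We call $T$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(B1)] $\E_{c(t)}(U(t))\le K^2\delta^2$ for $t\in I$.
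\item[(B2)] $\|1_JG\|_{N_0}\le\delta$ for every interval $J$ of length one.
\item[(B3)] $U=a+z$, where $a$ and $z$ are radial and have time frequencies in $|\omega|\le\Lambda$ and $|\omega|\ge8$ respectively, and
$$
\|z\|_Z\le K\delta,\qquad\|\Pi_ja\|_{\sigma_j}\le\delta\quad\text{for }|j|\ge10 .
$$
\end{itemize}
In the next five lemmas $T$ is admissible. We write $a=a_0+\sum_{|j|\ge2}a_j$, where $a_0=(\Pi_{-1}+\Pi_0+\Pi_1)a$ and $a_j=\Pi_ja$. The sum is finite.

\begin{lemma}\label{BANDS}
For $|j|\ge2$,
\begin{gather}
\|a_j\|_{L^\infty L^2}+|j|^{-1/2}\|\nabla a_j\|_{L^\infty L^2}+\|a_j\|_{\sigma_j}\lessapprox\delta,\label{AJ}\\
\|a_j\|_{W_0}\lessapprox\delta|j|\sigma_j^{2/3},\qquad\|a_j\|_{L^\infty L^4_b}\lessapprox\delta|j|\sigma_j^{1/3}.\label{AJW}
\end{gather}
Moreover,
\begin{equation}\label{A0}
\|a_0-P_{\le1}U\|_{L^\infty H^1}\lessapprox\delta,\qquad\|d^{-1}a_0\|_{W_0}+\|d^{-1}a_0\|_{L^\infty L^4_b}\lessapprox\delta^{1/2}.
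\end{equation}
\end{lemma}

\begin{proof}
By (B1), and since $U$ is free outside $I$, we have on all of $\R$
\begin{equation}\label{ULOW}
\|\nabla P_{\le1}U(t)\|_2+\|P_{>1}U(t)\|_2\lessapprox\delta,\qquad\|P_{\le1}U(t)\|_{L^4_b}\lessapprox\delta^{1/2}d(t).
\end{equation}
For the last bound we used $\|(e^{it\Delta}-1)P_{\le1}g\|_{H^1}\lesssim|t|\|\nabla P_{\le1}g\|_2$. By (B2), $\|G\|_{L^1(J;H^{-1})}\lesssim\delta$ on unit intervals $J$, and therefore
\begin{equation}\label{UT}
\|\partial_tP_{\le1}U\|_{L^1(J;L^2)}\lessapprox\delta .
\end{equation}
The kernels of the $\Pi_j$ decay rapidly, uniformly in $j$. They have mean zero for $j\ne0$ and mean one for $j=0$. So \eqref{UT} shows that $\Pi_jP_{\le1}U$ for $j\ne0$, and $(\Pi_0-1)P_{\le1}U$, are $\lessapprox\delta$ in $L^\infty H^1$.

Next let $u=\Pi_jP_{>1}U$, for any $j$. Then $\|u\|_{L^\infty L^2}\lessapprox\delta$, and pairing $\Delta u=\Pi_jP_{>1}G-i\partial_tu$ with $u$ gives $\|\nabla u\|_{L^\infty L^2}\lessapprox\la j\ra^{1/2}\delta$. The functions $\Pi_jz$ satisfy the same two bounds by (B3), and they vanish for $|j|\le7$.

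This proves the first two bounds in \eqref{AJ} and the first bound in \eqref{A0}. The rest of \eqref{A0} follows from \eqref{ULOW} and the first and third radial inequalities in Lemma \ref{SOB}. The third bound in \eqref{AJ} is (B3) if $|j|\ge10$. If $2\le|j|\le9$, it follows from $|a_j|\lessapprox\delta(r\la r\ra)^{-1/2}$.

By Bernstein's inequality in $t$ and by Lemma \ref{SOB} we have, respectively,
$$
|a_j|\lessapprox\delta(r\la r\ra)^{-1/2}\big(\sigma_j^{2/3}+\sigma_j\la r\ra^{1/2}\big),\qquad|a_j|\lessapprox\delta|j|\,r^{-1}.
$$
Using the first for $r\le\sigma_j^{-2}$ and the second for $r\geq\sigma_j^{-2}$, we get
$$
|a_j|\lessapprox\delta|j|\sigma_j^{2/3}r^{-1/2}\la r\ra^{-1/6}.
$$
This implies the $W_0$ bound. It also gives the $L^4_b$ bound on $r\le1$, and on $r\geq1$ after interpolation with the $L^2$ bound.
\end{proof}

We set
$$
z_1=Q_{\le\Lambda}z,\qquad U_1=Q_{\le\Lambda}U=a+z_1,\qquad U_2=U-U_1=\sum_{\nu>\Lambda}Q_\nu z .
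$$
By (B3) and \eqref{ZEMB},
\begin{equation}\label{ZB}
\begin{gathered}
\|Q_{\le\nu}z\|_{L^\infty H^1}+\|Q_{\le\nu}z\|_{W_0}\lessapprox\delta\qquad(\nu\le16\Lambda),\\
\|U_2\|_X\le\sum_{\nu>\Lambda}\zeta_\nu\lesssim K\delta\Lambda^{-1/2},\qquad\|U_2\|_S\lesssim K\eta\,\delta/\delta_0\le K\eta .
\end{gathered}
\end{equation}
Together with Lemma \ref{BANDS} and Bernstein's inequality in $t$, this gives
\begin{equation}\label{U1}
\|d^{-1}g\|_{W_0}+\|d^{-1}g\|_{L^\infty L^4_b}\lessapprox\delta^{1/2}\qquad\text{for }g=a,\ \partial_ta,\ U_1,\ \Lambda^{-1}\partial_tU_1 .
\end{equation}

\begin{lemma}\label{MOD}
For all $\nu$,
$$
\Lambda^8\|Q_\nu(1_If)\|_{L^1L^2}+\|Q_\nu U\|_{L^\infty L^2}\lesssim\Lambda^2\delta\nu^{-1/2}+\sum_{\nu'>\Lambda}\min(1,\nu'/\nu)\zeta_{\nu'}.
$$
Moreover $\|\partial_tQ_{\le\nu}U\|_{L^\infty L^2}\lesssim\Lambda^2\delta\nu^{1/2}$ for $\nu\le16\Lambda$.
\end{lemma}

\begin{proof}
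We claim that
\begin{equation}\label{OMEGA}
\|D_\tau U\|_{L^\infty L^2}\lesssim\Lambda^2\delta|\tau|^{1/2}+\sum_{\nu'>\Lambda}\min(1,\nu'|\tau|)\zeta_{\nu'} .
\end{equation}
For $|\tau|\le1$ this holds because $\|\partial_tU_1\|_{L^\infty L^2}\lessapprox\Lambda\delta$, by \eqref{ULOW} and \eqref{UT}.

Let $|\tau|\ge1$. Outside $I$ we use $\|(e^{i\tau\Delta}-1)g\|_2\lesssim\la\tau\ra^{1/2}\|g\|_m$. For $t_0<t$ in $I$ and $g=P_{\le1}U(t_0)$, the equation gives
\begin{multline*}
\|U(t)-g\|_2^2-\|U(t_0)-g\|_2^2\\
=2\int_{t_0}^t\IM\big(\la U,\Delta g\ra-c\la F(U),g\ra+\la f,U-g\ra\big)\,dt' .
\end{multline*}
Here $\|U(t_0)-g\|_2\lessapprox\delta$, $|\la U,\Delta g\ra|\lessapprox\delta^2$ and $\|g\|_{L^4_b}\lessapprox\delta^{1/2}$. By \eqref{ZB} and \eqref{U1}, $\|U\|_{S(J\cap I)}\lessapprox\Lambda^{1/32}\delta^{1/2}$ on unit intervals $J$. So $A=\sup\|U(t)-g\|_2$, taken over $t\in I\cap[t_0,t_0+|\tau|]$, satisfies
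$$
A^2\lessapprox\Lambda^{1/8}\delta^2|\tau|+\delta|\tau|^{1/2}A .
$$
This proves \eqref{OMEGA}.

By the hypotheses on $f$,
$$
\|D_\tau(1_If)\|_{L^1L^2}\lesssim\Lambda^{-8}\big(\|D_\tau U\|_{L^\infty L^2}+\delta|\tau|^{1/2}\big).
$$
The first statement now follows from \eqref{DIFF}. The second follows from \eqref{OMEGA} and \eqref{ZB}, since the kernel of $\partial_tQ_{\le\nu}$ has mean zero.
\end{proof}

We now construct a better decomposition. Let $\theta=Q_{\le1/2}\gamma$. This function has time frequencies in $[-1,1]$, and $|\theta|\lesssim d^{-10}$. Define
$$
a'=\Pi^{\lo}U+\Pi^{\hi}Q_{\le\Lambda/2}\,\G\big(\theta F(a)\big),\qquad z'=U-a' .
$$
These have the time frequency supports required in (B3). The next lemma is the heart of the proof.

\begin{lemma}\label{GEV}
For $|j|\ge10$ we have $\|\Pi_ja'\|_{\sigma_j}\lessapprox\delta^2$.
\end{lemma}

\begin{proof}
For such $j$, $\Pi_ja'=Q_{\le\Lambda/2}\Pi_j\G(\theta F(a))$. The operator $Q_{\le\Lambda/2}$ is convolution in $t$ with an $L^1$ kernel, so it can be discarded.

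\emph{Step 1: a localized linear estimate.} After the Fourier transform in $t$, $\G$ is convolution with $-e^{i\sqrt\omega|x|}/(4\pi|x|)$, where $\IM\sqrt\omega\ge0$. For radial $g$ this gives
\begin{gather*}
\Pi_j\G g(\cdot,r)=-\int_0^\infty n_{r,r'}(i\partial_t)\,g(\cdot,r')\,r'dr',\\
n_{r,r'}(\omega)=\frac{\pi(\omega-j)}{2r}\int_{|r-r'|}^{r+r'}e^{i\sqrt\omega\varrho}\,d\varrho .
\end{gather*}
Let $J$ be an interval with center $t_0$ and length $D\ge\la r\ra$. Put
$$
D_{r'}=\max(D,r'),\qquad\vartheta_{r'}(t)=\la(t-t_0)/D_{r'}\ra^{-1}.
$$
Since $|\omega|\ge1$ on the support of $n_{r,r'}$, we have, uniformly in $j$,
$$
|n_{r,r'}|+D_{r'}^{-1}|\partial_\omega n_{r,r'}|\lesssim\frac{\min(1,r,r')}{r}\lesssim\frac{\min(1,r')^{1/2}}{(r\la r\ra)^{1/2}} .
$$
By Plancherel's theorem and the Leibniz rule, this bounds the norm of $n_{r,r'}(i\partial_t)$ on $L^2(\vartheta_{r'}^{-2}dt)$. By duality it also bounds the norm on $L^2(\vartheta_{r'}^2dt)$. Therefore
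\begin{equation}\label{LOCLIN}
(r\la r\ra)^{1/2}\|\Pi_j\G g(\cdot,r)\|_{L^2(J)}\lesssim\int_0^\infty\|\vartheta_{r'}g(\cdot,r')\|_{L^2_t}\min(1,r')^{1/2}\,r'dr' .
\end{equation}

\emph{Step 2: one band.} We claim that for $|l|\ge2$ and $\sigma=\sigma_l$,
\begin{equation}\label{ONE}
\int_0^\infty w(r')^2\|\vartheta_{r'}a_l(\cdot,r')\|_{L^2_t}\min(1,r')^{1/2}\,r'dr'\lessapprox\delta\big(\sigma^{2/3}+\sigma D^{1/2}\big).
\end{equation}
By the bound on $\|a_l\|_\sigma$, the integrand is $\lessapprox\delta(\sigma^{2/3}+\sigma D_{r'}^{1/2})$ times $r'^{-b}$ if $r'\le1$, and times $r'^{-4/3}$ if $r'\ge1$. This gives \eqref{ONE} on the region $r'\le\max(D,\sigma^{-2})$.

Beyond that region we use the energy. On a dyadic shell $r'\sim R\ge D$, the Cauchy-Schwarz inequality bounds the integral by a constant times
$$
R^{-4/3}\cdot R^{1/2}\cdot R^{1/2}\|a_l\|_{L^\infty L^2}\lessapprox\delta R^{-1/3}.
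$$
The sum over $R\gtrsim\sigma^{-2}$ is $\lessapprox\delta\sigma^{2/3}$, which proves \eqref{ONE}.

\emph{Step 3: summation.} Expand $\theta F(a)$ into terms $\theta|x|^{-b}a_{j_1}a_{j_2}a_{j_3}$, with one factor conjugated. Label the factors so that $|j_1|\ge|j_2|,|j_3|$. A term contributes to $\Pi_j$ only if $|j\pm j_1\pm j_2\pm j_3|\le8$ for the appropriate signs. Hence $|j_1|\ge2$, and there are $O(1)$ choices of $j_1$ once $j_2$ and $j_3$ are given.

For $0\le y\le x$ we have $(x+y)^{2/3}\le x^{2/3}+(2^{2/3}-1)y^{2/3}$, and $2^{2/3}-1<\frac35$. So
$$
\sigma_{j_1}(\sigma_{j_2}\sigma_{j_3})^{3/5}\lesssim\sigma_j .
$$
By \eqref{AJW}, \eqref{A0} and the decay of $\theta$, the term is pointwise
$$
\lessapprox\delta\la j_2\ra\la j_3\ra(\sigma_{j_2}\sigma_{j_3})^{2/3}w^2|a_{j_1}| .
$$
By \eqref{LOCLIN} and \eqref{ONE}, its contribution to $\|\Pi_ja'\|_{\sigma_j}$ is $\lessapprox\delta^2\la j_2\ra\la j_3\ra(\sigma_{j_2}\sigma_{j_3})^{1/15}$. This is summable in $j_2$ and $j_3$.
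\end{proof}

\begin{lemma}\label{RAD}
We have $\|z'\|_Z\lesssim(1+K^3\eta^2+o(1))\delta$. Moreover $\|1_JG\|_{N_0}=o(1)\delta$ on unit intervals $J$.
\end{lemma}

\begin{proof}
We have $z'=\Pi^{\hi}\big(e^{it\Delta}U(0)+\G(G_0+\dots+G_4)\big)$, where
\begin{gather*}
G_0=(\gamma-\theta)F(a),\qquad G_1=\gamma\big(F(U_1)-F(a)\big),\qquad G_2=\gamma\big(F(U)-F(U_1)\big),\\
G_3=1_If,\qquad G_4=Q_{>\Lambda/2}\big(\theta F(a)\big).
\end{gather*}
By Lemma \ref{LIN}, the free term contributes $O(\delta)$, and it suffices to bound $m(\nu)\|Q_\nu G_i\|_N$ in $\ell^2(\nu\ge8)$.

\emph{The terms $G_0$ and $G_1$.} We show that, for $|\tau|\le1$ and $i=0,1$,
\begin{equation}\label{G01}
\|G_i\|_N+|\tau|^{-1/2}\|D_\tau G_i\|_N\lessapprox\delta^{3/2}.
\end{equation}
By \eqref{U1}, $|F(a)|+|\partial_tF(a)|\lessapprox\delta^{3/2}d^3|x|^{b/2}w^3$. Since $b<1$, the function $|x|^{b/2}w^3$ belongs to $L^{6/5}+L^2$. By \eqref{BV}, the functions $d^3(\gamma-\theta)$ and $|\tau|^{-1/2}d^3D_\tau(\gamma-\theta)$ are bounded in $L^1_t\cap L^2_t$. This gives \eqref{G01} for $G_0$.

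Up to conjugation, $G_1$ is a sum of terms $\gamma|x|^{-b}f_1f_2z_1$ with $f_1,f_2\in\{a,z_1\}$. We use \eqref{TRI1} with two factors in $W_0$. When $D_\tau$ falls on a factor $z_1$, that factor is placed in $X$. The required bounds are \eqref{ZB}, \eqref{U1} and
\begin{gather*}
\|z_1\|_X\lessapprox\delta,\qquad\|D_\tau z_1\|_X\lesssim\sum_{\nu\le\Lambda}\min(1,\nu|\tau|)\zeta_\nu\lessapprox\delta|\tau|^{1/2},\\
\|w(D_\tau\gamma)z_1\|_{L^2L^2}\lesssim\|D_\tau\gamma\|_{L^2}\|z_1\|_{L^\infty H^1}\lessapprox\delta|\tau|^{1/2}.
\end{gather*}
This proves \eqref{G01}. Since $\sum_{\nu\geq8}m(\nu)^2\nu^{-1}\lesssim\log\Lambda$, both terms contribute $o(1)\delta$, by \eqref{DIFF}.

\emph{The term $G_2$.} This is a sum of terms $\gamma|x|^{-b}f_1f_2U_2$ with $f_1,f_2\in\{U_1,U_2\}$. On the set $\{d\le2\}$ we have $\|f_i\|_W\lesssim K\eta$, and $\|D_\tau U_1\|_{W_0}\le\eta\min(1,\Lambda|\tau|)$ for $|\tau|\le1$. We apply \eqref{TRI1} with $g$ a factor $U_2$, choosing the one that carries $D_\tau$ if there is one. With \eqref{DIFF} and \eqref{CUT} this yields
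$$
\|Q_\nu G_2\|_N\lesssim(K\eta)^2\sum_{\nu'>\Lambda}\min(1,\nu'/\nu)^{1/p}\zeta_{\nu'} .
$$
Recall that $\nu^{-1/8}m(\nu)$ is nondecreasing, that \eqref{WEIGHT} holds, and that $\frac s2<\frac1p$. Schur's test then bounds the contribution of $G_2$ by $C(K\eta)^2\|z\|_Z\le CK^3\eta^2\delta$.

\emph{The term $G_3$.} By Lemma \ref{MOD} and the same Schur test, it contributes $o(1)\delta$.

\emph{The term $G_4$.} Its time frequencies are $O(\Lambda)$, and each of its trilinear terms contains a factor $a_j$ with $|j|\ge\Lambda/7$. By \eqref{TRI0}, \eqref{AJW} and \eqref{A0},
$$
\|G_4\|_{N_0}\lessapprox T_*\,\delta^2\exp(-\Lambda^{2/3}/12).
$$
So it contributes $o(1)\delta$. This is where the restriction $T\le T_*$ is essential.

Finally, let $|J|=1$. By \eqref{TRI0}, \eqref{ZB} and \eqref{U1}, $\|1_J\gamma F(U_1)\|_{N_0}\lessapprox\delta^{3/2}$ and $\|1_JG_2\|_{N_0}\lessapprox\delta\Lambda^{-1/2}$. Also $\|1_JG_3\|_{N_0}\le\Lambda^{-8}\delta$.
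\end{proof}

\begin{lemma}\label{ENE}
We have $\E_{c(T)}(U(T))\lesssim(1+o(1))\delta^2+\|z'\|_Z^2$.
\end{lemma}

\begin{proof}
Let $\Gamma=16\Lambda$, $U_\flat=Q_{\le\Gamma}U$, $U_\sharp=U-U_\flat$ and
$$
\mathcal K(g)=\tfrac12\la-\Delta\chi(-\Delta/\Gamma)g,g\ra .
$$
The operator $B=i\partial_tQ_{\le\Gamma}$ is a self-adjoint convolution in $t$, and
$$
\tfrac d{dt}\la BU,U\ra=-i\la BG,U\ra+i\la BU,G\ra .
$$
As $t\to+\infty$ and $t\to-\infty$, $\la BU,U\ra$ tends to $2\mathcal K(U(T))$ and $2\mathcal K(U(0))$ respectively. Integrating over $\R$, we get
\begin{equation}\label{ID}
\mathcal K(U(T))-\mathcal K(U(0))=-\RE\int_\R\la G,\partial_tU_\flat\ra\,dt .
\end{equation}
We split $G=\gamma F(U_\flat)+\gamma(F(U)-F(U_\flat))+1_If$.

\emph{The first term.} Since $c$ is nonincreasing, its contribution to \eqref{ID} is
$$
-\frac14\int_0^Tc\,\frac d{dt}\|U_\flat\|_{L^4_b}^4\,dt\le\frac14\|U_\flat(0)\|_{L^4_b}^4-\frac{c(T)}4\|U_\flat(T)\|_{L^4_b}^4 .
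$$
We have $U_\flat=a+Q_{\le\Gamma}z$. So \eqref{AJW}, \eqref{A0} and \eqref{ZB} give $\|U_\flat-P_{\le1}U\|_{L^\infty L^4_b}\lessapprox\delta$. We may therefore replace $U_\flat$ by $P_{\le1}U$ on the right, with an error $\lessapprox\delta^{5/2}$.

\emph{The second term.} Write $U_\flat=U_1+U_3$ with $U_3=Q_{\le\Gamma}U_2$. By \eqref{ZB},
\begin{gather*}
\|U_\sharp\|_X+\|U_3\|_X+\Lambda^{-1}\|\partial_tU_3\|_X\lessapprox\delta\Lambda^{-1/2},\\
\|U_\sharp\|_S\lessapprox1,\qquad\|U_3\|_{W_0}+\Lambda^{-1}\|\partial_tU_3\|_{W_0}\lessapprox\delta .
\end{gather*}
The integral is a sum of quartic terms. Each contains $U_\sharp$ and exactly one differentiated factor, which is $\partial_tU_1$ or $\partial_tU_3$.

Suppose that a term contains a second factor among $U_\sharp$, $U_3$, $\partial_tU_3$. We place these two factors in $X$, choosing two copies of $U_\sharp$ when possible, and the other two in $W$. At least one of the latter is not $U_\sharp$, and so gains $\delta^{1/2}$. By \eqref{TRI1} the term is $\lessapprox\Lambda\,\delta^{1/2}(\delta\Lambda^{-1/2})^2=\delta^{5/2}$.

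The remaining terms contain one $U_\sharp$, two $U_1$ and one $\partial_tU_1$. The last three factors have total time frequency at most $6\Lambda$, while $U_\sharp$ has time frequencies in $|\omega|\ge16\Lambda$. So we may replace $\gamma$ by $Q_{>\Lambda}\gamma$. By \eqref{BV}, $\|d^3Q_{>\Lambda}\gamma\|_{L^{p'}}\lesssim\Lambda^{-1/p'}$. H\"older's inequality and \eqref{U1} then bound these terms by
$$
\lessapprox\Lambda^{-1/p'}\cdot\Lambda\delta^{3/2}\cdot\|U_\sharp\|_{L^pL^4_b}\lessapprox\Lambda^{\frac1p-\frac12}\delta^{5/2}\le\delta^{5/2}.
$$

\emph{The third term.} Take $\nu_0\sim1/T_*$ and write $U_\flat=Q_{\le\nu_0}U+\sum_{\nu_0<\nu\le\Gamma}Q_\nu U$. We use Lemma \ref{MOD}, and for the first piece also $\|1_If\|_{L^1L^2}\le T_*^{1/2}\Lambda^{-8}\delta$. Each piece contributes $O(\Lambda^{-4}\delta^2)$, and there are $O(\Lambda)$ pieces.

Altogether,
$$
\mathcal K(U(T))+\tfrac14c(T)\|P_{\le1}U(T)\|_{L^4_b}^4\lesssim\E_1(U(0))+o(1)\delta^2 .
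$$
For $\nu\ge2\Lambda$ we have $Q_\nu U=Q_\nu z'$, and so
$$
\|q_\nu(-\Delta)U(T)\|_2=\lim_{t\to\infty}\|Q_\nu U(t)\|_2\le\|Q_\nu z'\|_{X_\nu}.
$$
Hence $\|U(T)\|_m^2\lesssim\mathcal K(U(T))+\|z'\|_Z^2$, and the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{KEY}]
Choose $K$ large depending on $b$, then $\eta=K^{-3/2}$, and then $\Lambda_0$. Call $T$ \emph{strictly admissible} if (B1)--(B3) hold with all right-hand sides halved. The time $T=0$ is strictly admissible, with $z=\Pi^{\hi}e^{it\Delta}U(0)$. By Lemmas \ref{GEV}, \ref{RAD} and \ref{ENE}, an admissible $T$ satisfies the halved (B2) and (B3), and the halved (B1) at $t=T$.

When $T$ is increased to $T'$, the extended function $U$ changes by
$$
\G\big(1_{[T,T']}(cF(U)+f)\big).
$$
We add its $\Pi^{\hi}$ part to $z$ and its $\Pi^{\lo}$ part to $a$. This does not change $\Pi_ja$ for $|j|\ge10$. By \eqref{REG}, Lemma \ref{LIN} and \eqref{WEIGHT}, the change in $z$ tends to zero in $Z$ as $T'-T\to0$, uniformly in $T$.

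Since also $U\in C([0,T_1];H^s)$, there is $\tau_0>0$ with the following property: if $T$ is strictly admissible, then every $T'\le T_1$ in $[T,T+\tau_0]$ is admissible. By the lemmas, all these $T'$ are strictly admissible. After finitely many steps we reach $T_1$. The bound \eqref{SPLIT} follows from \eqref{ZEMB}, \eqref{AJ}, \eqref{A0}, \eqref{ULOW} and \eqref{ZB}.
\end{proof}

\begin{remark}\label{FINITE}
Let $U$ be any radial regular function on a compact interval, extended as above. Then $\Pi^{\hi}U\in Z$ by Lemma \ref{LIN}, and $\Pi^{\lo}U\in L^\infty H^1$ by the equation. So $|x|^{1/2}U\in L^2L^\infty$ on that interval, by \eqref{ZEMB} and Lemma \ref{SOB}.
\end{remark}

\subsection{$\dot H^{s_c}$-Theory}

We now prove Theorem \ref{MAIN}. It is convenient to prescribe the data at time $1$, so that $u(1)=u_0$. We write $v(t)=e^{i(t-1)\Delta}u_0$. The pseudoconformal transform
$$
\tilde u(t,x)=|t|^{-3/2}e^{i|x|^2/4t}\,u(-1/t,-x/t),\qquad-1\le t<0,
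$$
maps free solutions to free solutions. It maps solutions of the INLS equation with data in $L^2$ to solutions of
\begin{equation}\label{PC}
i\partial_t\tilde u+\Delta\tilde u=|t|^{1+b}F(\tilde u).
\end{equation}
A change of variables shows that $\|u\|_S\le\|\tilde u\|_S$ on corresponding time intervals. By the explicit formula for the propagator,
$$
\tilde v(t)=e^{it\Delta}\phi,\qquad\phi(x)=(4\pi i)^{-3/2}\,\widehat{v(0)}(x/2).
$$
So $u_0\mapsto\phi$ is a multiple of an isometry from $\dot H^s$ to $L^2(|x|^{2s}dx)$.

Fix $\mu\le(10^4K^2)^{-1}$, and let $\mathcal Rg(x)=\mu^{2+b/2}g(\mu x)$. This map preserves $\||x|^sg\|_2$ and multiplies $\|g\|_2$ by $\mu^s$. The functions
$$
\tilde u_n(t)=\mathcal R^n\tilde u(\mu^{2n}t),\qquad n\ge0,
$$
also solve \eqref{PC}. They are the transforms of $\mu^{-n(1-b/2)}u(\mu^{-2n}t,\mu^{-n}x)$. Their linear parts are $e^{it\Delta}\phi_n$, with $\phi_n=\mathcal R^n\phi$. We shall study each $\tilde u_n$ on the fixed interval $I_\mu=[-1,-\mu^2]$.

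The linear part has infinite energy in general. We split it into a part $V$ that can be included in the truncated energy, and a part $h$ that is small and far from the origin. Let
$$
\kappa=\tfrac{1-b}8,\qquad\ell=\tfrac{\mu^2}8,\qquad\chi_Y(x)=\chi\big(|x|/(\ell Y)\big),
$$
and define the seminorms
\begin{gather*}
c_Y(\phi)=Y^s\big\|P_Y\big((1-\chi_Y)\phi\big)\big\|_2,\\
\beta(\phi)=\sup_{Y\ge1}\,Y^{-\frac b2-\kappa}\int_{|x|\le Y}\min(Y,|x|^{-1})|\phi|\,dx .
\end{gather*}

\begin{lemma}\label{FAR}
Let $\phi$ be a radial Schwartz function and $Y_0\ge1/\ell$. For $t\in I_\mu$ we have $e^{it\Delta}\phi=V+h$, where
$$
V=e^{it\Delta}\Big(P_{\le Y_0}\phi+\sum_{Y>Y_0}P_Y\big((1-\chi_Y)\phi\big)\Big)+e,\qquad\|e\|_{C^2_tH^2}\le C_\mu\beta(\phi)Y_0^{-10}.
$$
The function $h$ is radial and belongs to $C^\infty_tH^\infty$. It satisfies $(i\partial_t+\Delta)(h+e)=0$ and
$$
|h|+|x|^{-2}|\partial_th|\le H(x):=C_\mu\beta(\phi)\,|x|^{-1+\frac b2+\kappa}\,1_{|x|\ge\ell Y_0}.
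$$
\end{lemma}

\begin{proof}
Let $g_Y=e^{it\Delta}P_Y(\chi_Y\phi)$, and put
$$
e=\sum_{Y>Y_0}\chi_Yg_Y,\qquad h=\sum_{Y>Y_0}(1-\chi_Y)g_Y .
$$
For $x,y\in\operatorname{supp}\chi_Y$ and $|\xi|\ge Y/2$ we have $|x-y-2t\xi|\ge\mu^2Y/2$. By non-stationary phase, the kernel of $\chi_Ye^{it\Delta}P_Y$ on $\operatorname{supp}\chi_Y$ is $O(Y^{-M})$ for every $M$, and so are its derivatives. Since $\|\chi_Y\phi\|_1\le Y^2\beta(\phi)$, the bound on $e$ follows.

For radial $g$, the function $rg$ evolves by the one-dimensional equation, so that $|x||e^{it\Delta}g|\lesssim|t|^{-1/2}\||x|^{-1}g\|_1$. Also $\||x|^{-1}P_Yg\|_1\lesssim\int\min(Y,|x|^{-1})|g|\,dx$, and the same holds for $Y^{-2}\Delta P_Y$. Therefore
$$
|g_Y|+Y^{-2}|\partial_tg_Y|\le C_\mu\beta(\phi)Y^{\frac b2+\kappa}|x|^{-1}.
$$
We sum this over $Y\le|x|/\ell$.
\end{proof}

From now on $\mathcal C$ is a compact set of radial functions in $\dot H^s$. Constants $C$ may depend on $\mathcal C$ and $\mu$, but not on $\Lambda$ or $n$. We write $g^\lambda(x)=\lambda^{-1+b/2}g(x/\lambda)$, so that $\|g^\lambda\|_{\dot H^a}=\lambda^{s-a}\|g\|_{\dot H^a}$.

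\begin{lemma}\label{CHOICE}
Let $\Lambda$ be large, depending on $\mathcal C$. For every Schwartz $u_0\in\mathcal C$ there is $\lambda\in[T_*^{1/4},T_*^{1/2}]$ with the following property. Take $Y_0\sim\lambda^{\frac{1-b}{6+2b}}$, let $V_n$ and $h_n$ be given by Lemma \ref{FAR} for $\phi_n$, and define $\varepsilon_n\geq0$ by
$$
\varepsilon_n^2=\sup_{t\in I_\mu}\E_1\big(V_n(t)^\lambda\big)+Y_0^{-2}\beta(\phi_n)^2 .
$$
Then for all $n\ge0$
$$
\varepsilon_n\le\delta_0/6,\qquad\|V_n\|_{L^\infty L^2}\le\Lambda Y_0^s,\qquad\beta(\phi_n)\le C .
$$
Moreover, for fixed $\Lambda$, $\varepsilon_n\to0$ as $n\to\infty$, uniformly in $u_0$.
\end{lemma}

\begin{proof}
By scaling,
$$
c_Y(\phi_n)=(Y\mu^n)^s\big\|P_{Y\mu^{-n}}\big((1-\chi_{Y\mu^n})\phi\big)\big\|_2 .
$$
The map $(Y,n)\mapsto(Y\mu^n,Y\mu^{-n})$ is injective. Summing first in the frequency, we obtain
\begin{equation}\label{SQ}
\sum_{n\ge0}\sum_Yc_Y(\phi_n)^2\lesssim\sum_{Y'}Y'^{2s}\|\phi\|_{L^2(|x|\ge\ell Y')}^2\le C\||x|^s\phi\|_2^2 .
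\end{equation}
By Cauchy-Schwarz, the integral in the definition of $\beta(\phi)$ is $\lesssim Y^{b/2}\log(2Y)\||x|^s\phi\|_2$. By Hardy's inequality for $\hat\phi$, $\|P_{\le Y_0}\phi\|_2\lesssim Y_0^s\||x|^s\phi\|_2$. These bounds give $\beta(\phi_n)\le C$ and $\|V_n\|_{L^\infty L^2}\le CY_0^s$.

To estimate the energy of the three pieces of $V_n$, we use Lemma \ref{SOB} in the form
$$
\E_1(g)\lesssim\big(1+\|g\|_{\dot H^s}^2\big)\|g\|_m^2 .
$$
The piece $e$ contributes $O(Y_0^{-1})$. Since $\lambda^{2-2s}\sim Y_0^{6+2b}$, the piece $P_{\le Y_0}\phi_n$ contributes at most
$$
CY_0^{4s}\cdot Y_0^{2+2s}\lambda^{2s-2}\le CY_0^{-(1-b)} .
$$
Both are $o(\delta_0^2)$, because $Y_0\ge\exp(\Lambda^{2/3}/C)$.

The remaining piece is bounded in $\dot H^s$, by \eqref{SQ}. Put $C_Y^2=\sum_nc_Y(\phi_n)^2$ and $L=\Lambda^{1/2}$. For every $n$, this piece contributes at most a constant times
\begin{multline*}
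\sum_{Y>Y_0}m\big(Y^2/\lambda^2\big)^2\Big(\frac\lambda Y\Big)^{2s}c_Y(\phi_n)^2\\
\lesssim\Lambda^{1-s}\sum_Y\min\Big(\frac Y{\lambda L},\frac{\lambda L}Y\Big)^\kappa C_Y^2+\eta^{-2}\delta_0^2\sum_{Y>Y_0}C_Y^2 .
\end{multline*}
The last term is $o(\delta_0^2)$ uniformly on $\mathcal C$, by \eqref{SQ} and compactness. There are $\sim\Lambda^{2/3}$ dyadic numbers $\lambda$ in $[T_*^{1/4},T_*^{1/2}]$. Averaging over them, we find one for which the first term is at most
$$
C\Lambda^{1-s-\frac23}\le C\Lambda^{-1/6}=o(\delta_0^2).
$$
This proves the bound on $\varepsilon_n$.

Now fix $\Lambda$, so that $\lambda$ ranges over a finite set. The seminorms
$$
\|P_{\le Y_0}\phi_n\|_2,\qquad\beta(\phi_n),\qquad\Big(\sum_Yc_Y(\phi_n)^2\Big)^{1/2}
$$
are bounded by a multiple of $\||x|^s\phi\|_2$, uniformly in $n$. They tend to zero when $\phi$ is Schwartz. For the first two this holds because $\|\phi_n\|_2\to0$ and $\|\phi_n\|_\infty\to0$, and for the third by \eqref{SQ}. So they tend to zero uniformly on compact sets, and the same is true of $\varepsilon_n$.
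\end{proof}

Let $u_0\in\mathcal C$ be a nonzero Schwartz function, and let $u$ be the maximal solution. As long as $u$ is defined at time $\mu^{-2n}$, we set
$$
\psi_n=\tilde u_n(-1)-e^{-i\Delta}\phi_n,\qquad\rho_n=\E_1(\psi_n^\lambda)^{1/2}.
$$
By Proposition \ref{LWP}(ii) applied to \eqref{PC}, $\psi_n\in H^s$. Note that $\psi_0=0$.

\begin{lemma}\label{STEP}
Let $\Lambda$ be large, depending on $\mathcal C$. Suppose that $\rho_n\le\delta_0/6$ and $\|\psi_n\|_2\le\Lambda Y_0^s$. Then $\tilde u_n$ exists on $I_\mu$, and $\|\tilde u_n\|_{S(I_\mu)}\le C(\mathcal C,\Lambda)$. Moreover,
$$
\rho_{n+1}\le\tfrac12(\rho_n+\varepsilon_n),\qquad\|\psi_{n+1}\|_2\le\Lambda Y_0^s .
$$
\end{lemma}

\begin{proof}
We drop the index from $V_n$ and $h_n$. Put
$$
\beta=\beta(\phi_n),\qquad\delta=3(\rho_n+\varepsilon_n),\qquad c(t)=|t|^{1+b}.
$$
Then $\beta/Y_0\le\delta\le\delta_0$. Let $I=[-1,t_1]\subset I_\mu$ be an interval on which $\tilde u_n$ exists. The function $U=\tilde u_n-h$ is regular on $I$, and it solves
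$$
i\partial_tU+\Delta U=cF(U)+f,\qquad f=c\big(F(U+h)-F(U)\big)+(i\partial_t+\Delta)e .
$$
Since $\E_c(g+g')\le8(\E_c(g)+\E_c(g'))$ and $U(-1)=\psi_n+V(-1)$, we have $\E_1(U(-1)^\lambda)\le\delta^2$.

\emph{Step 1: the forcing term.} With $H$ as in Lemma \ref{FAR}, define
\begin{align*}
k_1(t)&=\big\||x|^{-b}(|U(t)|+H)H\big\|_\infty,\\
k_2(t)&=\big\||x|^{1-b}(|U(t)|^2+H^2)H\big\|_2+\beta .
\end{align*}
Since $6\kappa<1-b$, we have $\||x|^{1-b}H^3\|_2\le C\beta^3$. By Lemma \ref{FAR}, $|h(t)-h(t')|\lesssim|t-t'|^{1/2}|x|H$. It follows that
\begin{gather*}
\|f(t)\|_2\le C\min\big\{k_2(t),\ k_1(t)\|U(t)\|_2+1\big\},\\
\|f(t)-f(t')\|_2\le C\big(k_1(t)+k_1(t')\big)\|U(t)-U(t')\|_2+C\big(k_2(t)+k_2(t')\big)|t-t'|^{1/2}.
\end{gather*}
We claim that
\begin{equation}\label{KK}
\|k_1\|_{L^1(I)}\le\Lambda^{-9},\qquad\|k_2\|_{L^2(I)}\le\Lambda^{-9}\delta\lambda^{1-s}.
\end{equation}
By Remark \ref{FINITE}, these norms are finite, and hence continuous in $t_1$. So it is enough to assume \eqref{KK} and improve it.

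Assume \eqref{KK}. Then $\|U\|_{L^\infty L^2}\le\|U(-1)\|_2+\|f\|_{L^1L^2}$ gives
\begin{equation}\label{MASS}
\|U\|_{L^\infty L^2}\le5\Lambda Y_0^s .
\end{equation}
The rescaled function $t\mapsto U(\lambda^{-2}t-1)^\lambda$ is defined on an interval of length at most $\lambda^2\le T_*$. It satisfies the hypotheses of Proposition \ref{KEY} with $c_0=\mu^{2+2b}$, the function $k$ being the rescaling of $C(k_1+k_2/(\delta\lambda^{1-s}))$. Undoing the scaling in \eqref{SPLIT}, we get $U=U_1+U_2$ with
\begin{gather*}
\|\nabla U_1\|_{L^\infty L^2}\le\Lambda^2\lambda^{1-s},\\
\|U_2\|_{L^\infty L^2}+\|U_2\|_S+\||x|^{1/2}U_2\|_{L^{8/3}L^\infty}\le\Lambda^2 .
\end{gather*}
Recall that $\lambda^{1-s}\sim Y_0^{3+b}$. By Lemma \ref{SOB} and \eqref{MASS},
$$
|U_1|\le C\Lambda^2Y_0^{\frac{7+3b}4}|x|^{-1}.
$$
Since $H$ is supported in $|x|\ge\ell Y_0$, we deduce
\begin{align*}
\|k_1\|_{L^1(I)}&\le C\Lambda^2\big(Y_0^{\frac{7+3b}4-2-\frac b2+\kappa}+Y_0^{-1}\big)\le C\Lambda^2Y_0^{-\kappa},\\
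\|k_2\|_{L^2(I)}&\le C\beta\Lambda^3Y_0^{s+\frac{3+3b}4+\kappa}\le C\beta\Lambda^3Y_0^{\frac32+b}\le C\Lambda^3Y_0^{-1/2}\delta\lambda^{1-s}.
\end{align*}
As $Y_0$ is exponentially large in $\Lambda^{2/3}$, this improves \eqref{KK}, and the claim is proved.

Now $U_1\in L^\infty H^1$, $U_2\in S$ and $H\in L^4_b$, with bounds independent of $t_1$ and $n$. So $\|\tilde u_n\|_{S(I)}\le C(\mathcal C,\Lambda)$. By Proposition \ref{LWP}(iii), the solution exists on all of $I_\mu$.

\emph{Step 2: contraction.} We have $\psi_{n+1}=\mathcal R\big(U(-\mu^2)-V(-\mu^2)\big)$. By \eqref{MASS},
$$
\|\psi_{n+1}\|_2\le6\mu^s\Lambda Y_0^s\le\Lambda Y_0^s .
$$
Let $g=(U(-\mu^2)-V(-\mu^2))^\lambda$, so that $\psi_{n+1}^\lambda=\mathcal Rg$. By Proposition \ref{KEY}, $\E_{c_0}(g)\le16K^2\delta^2$. Since $m$ is increasing, $\|\mathcal Rg\|_m\le\mu^s\|g\|_m$. Moreover,
$$
\|P_{\le1}\mathcal Rg\|_{L^4_b}^4=\mu^{5+3b}\|P_{\le1/\mu}g\|_{L^4_b}^4\le8\mu^{3+b}c_0\|P_{\le1}g\|_{L^4_b}^4+C\|g\|_m^4 .
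$$
By the choice of $\mu$, and for $\Lambda$ large,
$$
\rho_{n+1}^2\le8\mu\,\E_{c_0}(g)+C\E_{c_0}(g)^2\le128\mu K^2\delta^2+C\delta^4\le\delta^2/36 .
$$
This is the stated bound.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{MAIN}]
Fix $\mathcal C$, and then $\Lambda$ as in Lemmas \ref{CHOICE} and \ref{STEP}. Let $u_0\in\mathcal C$ be a nonzero Schwartz function. Since $\psi_0=0$ and $\varepsilon_n\le\delta_0/6$, Lemma \ref{STEP} applies for every $n$, by induction. So $u$ exists on $[1,\infty)$. With $t_n=\mu^{-2n}$, the scale invariance of $S$ gives
$$
\|u\|_{S([t_n,t_{n+1}])}\le C(\mathcal C,\Lambda).
$$

Since $\varepsilon_n\to0$, we also have $\rho_n\to0$, uniformly in $u_0$. By \eqref{WEIGHT} and interpolation,
$$
\|\psi_n\|_{\dot H^s}=\|\psi_n^\lambda\|_{\dot H^s}\lesssim\|\psi_n^\lambda\|_2^{1-s}\rho_n^s+\delta_0^{-1}\rho_n\longrightarrow0 .
$$
After rescaling, the pseudoconformal transform of $e^{i(t-t_n)\Delta}u(t_n)-v(t)$ is $e^{i(t+1)\Delta}\psi_n$. Therefore
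$$
\|e^{i(t-t_n)\Delta}u(t_n)\|_{S([t_n,\infty))}\le\|v\|_{S([t_n,\infty))}+C\|\psi_n\|_{\dot H^s}.
$$
The right-hand side tends to zero uniformly in $u_0$. So it is at most $\eta_1$ for some $n$ that depends only on $\mathcal C$. By Proposition \ref{LWP}(i), $\|u\|_{S([t_n,\infty))}\le2\eta_1$. We conclude that
$$
\|u\|_{S([1,\infty))}\le C(\mathcal C)\qquad\text{for all Schwartz }u_0\in\mathcal C .
$$

Finally, let $u_0\in\dot H^s$ be any radial function. Choose radial Schwartz functions that converge to $u_0$, and let $\mathcal C$ consist of these functions together with $u_0$. By continuous dependence, the solution with data $u_0$ satisfies the same bound on every compact subinterval of its forward lifespan. By Proposition \ref{LWP}(iii), it is global forward in time and scatters. Negative times are treated by applying this to $\bar u(-t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT}
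L.~Aloui and S.~Tayachi.
\newblock Local well-posedness for the inhomogeneous nonlinear {S}chr\"odinger equation.
\newblock {\em Discrete Contin. Dyn. Syst.}, 41:5409--5437, 2021.

\bibitem{BECKNER}
W.~Beckner.
\newblock Pitt's inequality with sharp convolution estimates.
\newblock {\em Proc. Amer. Math. Soc.}, 136:1871--1885, 2008.

\bibitem{BGG}
G.~Benettin, L.~Galgani, and A.~Giorgilli.
\newblock Realization of holonomic constraints and freezing of high frequency degrees of freedom in the light of classical perturbation theory. {I}.
\newblock {\em Comm. Math. Phys.}, 113:87--103, 1987.

\bibitem{BOURGAIN}
J.~Bourgain.
\newblock Scattering in the energy space and below for 3{D} {NLS}.
\newblock {\em J. Anal. Math.}, 75:267--297, 1998.

\bibitem{CCF}
L.~Campos, S.~Correia, and L.~G. Farah.
\newblock Sharp well-posedness and ill-posedness results for the inhomogeneous {NLS} equation.
\newblock arXiv:2210.07060.

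\bibitem{CW0}
T.~Cazenave and F.~B. Weissler.
\newblock The {C}auchy problem for the critical nonlinear {S}chr\"odinger equation in {$H^s$}.
\newblock {\em Nonlinear Anal.}, 14:807--836, 1990.

\bibitem{CW}
T.~Cazenave and F.~B. Weissler.
\newblock Rapidly decaying solutions of the nonlinear {S}chr\"odinger equation.
\newblock {\em Comm. Math. Phys.}, 147:75--100, 1992.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao.
\newblock Global existence and scattering for rough solutions of a nonlinear {S}chr\"odinger equation on $\R^3$.
\newblock {\em Comm. Pure Appl. Math.}, 57:987--1014, 2004.

\bibitem{DINH}
V.~D. Dinh.
\newblock Energy scattering for a class of the defocusing inhomogeneous nonlinear {S}chr\"odinger equation.
\newblock arXiv:1710.05766.

\bibitem{DODSON}
B.~Dodson.
\newblock Global well-posedness and scattering for nonlinear {S}chr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial.
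\newblock {\em Camb. J. Math.}, 7:283--318, 2019.

\bibitem{DODSONW}
B.~Dodson.
\newblock Global well-posedness and scattering for the radial, defocusing, cubic nonlinear wave equation.
\newblock {\em Duke Math. J.}, 170, 2021.

\bibitem{DODSON2}
B.~Dodson.
\newblock Scattering for the defocusing, cubic nonlinear {S}chr\"odinger equation with initial data in a critical space.
\newblock {\em Int. Math. Res. Not. IMRN}, 2023.

\bibitem{GENSTU}
F.~Genoud and C.~A. Stuart.
\newblock Schr\"odinger equations with a spatially decaying nonlinearity: existence and stability of standing waves.
\newblock {\em Discrete Contin. Dyn. Syst.}, 21:137--186, 2008.

\bibitem{GV}
J.~Ginibre and G.~Velo.
\newblock Scattering theory in the energy space for a class of nonlinear {S}chr\"odinger equations.
\newblock {\em J. Math. Pures Appl.}, 64:363--401, 1985.

\bibitem{GUZMAN}
C.~M. Guzm\'an.
\newblock On well posedness for the inhomogeneous nonlinear {S}chr\"odinger equation.
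\newblock {\em Nonlinear Anal. Real World Appl.}, 37:249--286, 2017.

\bibitem{IK}
A.~D. Ionescu and C.~E. Kenig.
\newblock Well-posedness and local smoothing of solutions of {S}chr\"odinger equations.
\newblock {\em Math. Res. Lett.}, 12:193--205, 2005.

\bibitem{KATO}
T.~Kato.
\newblock On nonlinear {S}chr\"odinger equations.
\newblock {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 46:113--129, 1987.

\bibitem{KT}
M.~Keel and T.~Tao.
\newblock Endpoint {S}trichartz estimates.
\newblock {\em Amer. J. Math.}, 120:955--980, 1998.

\bibitem{KM}
C.~E. Kenig and F.~Merle.
\newblock Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing {NLS} in 3 dimensions.
\newblock {\em Trans. Amer. Math. Soc.}, 362:1937--1962, 2010.

\bibitem{MIZ}
H.~Mizutani.
\newblock Global-in-time smoothing effects for {S}chr\"odinger equations with inverse-square potentials.
\newblock {\em Proc. Amer. Math. Soc.}, 146:295--307, 2018. arXiv:1610.01745.

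\bibitem{PARK}
D.~Park.
\newblock Global well-posedness and scattering of the defocusing energy-critical inhomogeneous nonlinear {S}chr\"odinger equation with radial data.
\newblock arXiv:2307.07204.

\bibitem{PECHER}
H.~Pecher.
\newblock Solutions of semilinear {S}chr\"odinger equations in {$H^s$}.
\newblock {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 67:259--296, 1997.

\bibitem{SZ}
Q.~Su and Z.~Zhao.
\newblock Global well-posedness and scattering for the three-dimensional defocusing cubic {S}chr\"odinger equation in {$H^s$}, $s>\frac12$.
\newblock arXiv:2609.24830.

\bibitem{WX}
Y.~Wang and C.~Xu.
\newblock Defocusing $\dot H^{1/2}$-critical inhomogeneous nonlinear {S}chr\"odinger equations.
\newblock {\em J. Math. Anal. Appl.}, 521, 2023.

\bibitem{YZL}
B.~Yang, L.~Zhang, and B.~Liu.
\newblock Global well-posedness and scattering for defocusing energy-critical inhomogeneous {NLS} in dimensions $d\ge3$.
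\newblock arXiv:2604.16856.

\end{thebibliography}

\end{document}
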